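\documentclass[12pt, leqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Sch}{\operatorname{Sch}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\Full}{[\Omega,F]_\infty}
\newcommand{\bnum}{\begin{enumerate}[{\rm (i)}]}
\newcommand{\bna}{\begin{enumerate}[{\rm (a)}]}
\newcommand{\ee}{\end{enumerate}}

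\title[Groups with tree-like actions]{Virtual specialness for groups with tree-like actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we characterize virtually special groups by the shape of their Schreier graphs. We prove that a group of type $\FP_2$, for instance \emph{any} finitely presented group, embeds virtually in a right-angled Artin group if and only if its elements are separated by finite actions of bounded treewidth. It is enough to bound the treewidth of large balls, so that the Schreier graphs are allowed to be expanders. Both statements come from a factorization theorem: an action of such a group that has asymptotic dimension at most one, and is locally modelled on finite actions, factors through a virtually special quotient. As an application, we determine the finitely presented subgroups of the bounded full group of every free probability-measure-preserving action of a finitely generated free group. They are exactly the finitely presented virtually special groups.
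\end{abstract}

\setcounter{tocdepth}{1}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group and let $X$ be a $G$-set. The \emph{Schreier graph} $\Sch(X)$ records the action of the generators on $X$, and it is the Cayley graph when $X=G$. Groups with tree-like Cayley graphs are completely understood. The Cayley graph has finite \emph{treewidth} if and only if $G$ is virtually free (see \cite{KL05}, which builds on \cite{MS83,Dun85}). When $G$ is finitely presented, the same conclusion holds as soon as the Cayley graph has \emph{asymptotic dimension} at most one (\cite{FW07,Gen08}).

Many more groups appear if the action is only required to be faithful. Salo proved that every right-angled Artin group embeds in the topological full group of a full shift (\cite{Sal21}). The periodic orbits of the shift then give finite actions of bounded treewidth which together separate the elements of the group. This property passes to subgroups and to finite extensions. It is therefore shared by all \emph{virtually special} groups in the sense of Haglund and Wise (\cite{HW08}), a class which contains the Coxeter groups and the fundamental groups of closed hyperbolic $3$-manifolds (see \cite{Ago13,HW10}). In the opposite direction, Le Boudec and Matte Bon proposed to study the geometric properties common to all faithful Schreier graphs of a given group, and they obtained lower bounds on growth for several classes of solvable groups (\cite{LM22}). These results lead to the converse problem for Salo's theorem: \emph{which finitely presented groups are separated by finite actions with tree-like Schreier graphs?} We do not know a place where the problem is posed in exactly this form.

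In this paper, we solve the problem for all groups of type $\FP_2$, and in particular for all finitely presented groups. The virtually special groups are the only examples. No hyperbolicity, no solvability and no action on a cube complex is assumed. Thus virtually special groups are related to faithful actions with finite orbits in the way that virtually free groups are related to free actions.

We now describe the results in more detail. A $G$-set is called \emph{approximable} if each ball in its Schreier graph also occurs in a finite $G$-set (see Definition \ref{Def: approximable}). For a group $G$ of type $\FP_2$, Theorem \ref{Thm: main} states that the following conditions are equivalent:
\bna
\item $G$ is virtually special,
\item the elements of $G$ are separated by finite $G$-sets of bounded treewidth,
\item there are finite $G$-sets $X_n$ whose balls of radius $r_n\to\infty$ have bounded treewidth, such that each $g\ne1$ acts non-trivially on infinitely many $X_n$,
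\item $G$ has a faithful approximable action of asymptotic dimension at most one.
\ee
Conditions (c) and (d) involve no amenability. The graphs in (c) may be expanders, and those in (d) may be regular trees. Example \ref{Ex: sharp} shows that the implication from (d) to (a) fails for finitely generated groups, fails without approximability, and fails in dimension two.

The main step is a factorization theorem (Theorem \ref{Thm: factorization}). Let $X$ be an approximable $G$-set of asymptotic dimension at most one, not necessarily faithful. We colour $X$ with two colours so that the monochromatic components, called \emph{cells}, have bounded size. Only finitely many local pictures occur, and each of them can be completed to a finite action. This gives a finite quotient $Q$ of $G$ in which every cell of $X\times Q$ embeds together with its neighbours (Proposition \ref{Prop: cell datum}). The images in $Q$ of the pairs of adjacent cells, called \emph{walls}, index the generators of a right-angled Coxeter group $W$. By recording the walls crossed along a path, we obtain a homomorphism
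$$
\Psi\colon G\longrightarrow W\wr Q.
$$
The group $W$ also acts on the set of cells, and this action recovers the action of $G$ (Lemma \ref{Lem: tracking}). Hence the kernel of $\Psi$ acts trivially on $X$.

Two ideas in this construction are taken from the theory of special cube complexes. The map to a right-angled Coxeter group that reads off wall crossings is due to Haglund and Wise (\cite{HW08}). The action on cells resembles their canonical completion, especially in the form of Shepherd's imitator (\cite{She23}). In those works a special cube complex is given and finite covers are produced from it. Here we start from the finite covers, and our walls are versions of Dunwoody's tracks (\cite{Dun85}).

Finally we consider measure-preserving actions. Let a non-trivial finitely generated free group $F$ act freely on a standard probability space $\Omega$, preserving the measure. Its \emph{bounded full group} $\Full$ consists of the transformations that are given piecewise by finitely many elements of $F$. Theorem \ref{Thm: full group} says that a finitely presented group embeds in $\Full$ if and only if it is virtually special. The answer depends neither on the action nor on the rank of $F$. In particular, all finitely presented subgroups of the topological full group of a full shift over $F$ are virtually special (Corollary \ref{Cor: topological}). We conjecture that a finitely presented group is virtually special whenever it has a faithful probability-measure-preserving action with Schreier graphs of bounded treewidth. We do not prove this. By Theorem \ref{Thm: factorization}, it would be enough to show that such an action is approximable on an invariant set of full measure.

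The sections are arranged in the following way. Section \ref{Sec: prelim} collects what we need on virtually special groups, finiteness properties and Schreier graphs. Section \ref{Sec: cells} treats approximable actions and their cells. Section \ref{Sec: walls} constructs the homomorphism $\Psi$ and proves the factorization theorem. Section \ref{Sec: finite} applies it to finite actions, and Section \ref{Sec: measure} to measure-preserving actions.

\subsection*{Convention}
The following notation is in force everywhere.
\begin{enumerate}[{\rm (1)}]
\item Groups act on the right, and $G_x$ is the stabilizer of a point $x$. A family of $G$-sets is \emph{separating} if every $g\ne1$ acts non-trivially on one of them.
\item A \emph{generating set} $S$ is finite and symmetric and contains $1$. Thus $S^r$ is the set of elements of length at most $r$.
\item Graphs are simple and may be disconnected. A set of vertices is regarded as an induced subgraph. For $a,b\in\Z$, the symbol $[a,b]$ stands for $\{k\in\Z\mid a\le k\le b\}$.
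\end{enumerate}

\section{Preliminaries}\label{Sec: prelim}

\subsection{Virtually special groups}

Let $\Lambda$ be a finite graph. The \emph{right-angled Coxeter group} $W(\Lambda)$ has a generator $t_v$ for each vertex $v$, and the relations
$$
t_v^2=1, \qquad t_ut_v=t_vt_u \quad\text{if $u$ and $v$ are joined in $\Lambda$}.
$$
Omitting the relations $t_v^2=1$ gives the \emph{right-angled Artin group} of $\Lambda$.

\begin{definition}
A finitely generated group is \emph{virtually special} if one of its subgroups of finite index embeds in $W(\Lambda)$ for some finite graph $\Lambda$.
\end{definition}

One obtains the same class by using right-angled Artin groups, or fundamental groups of special cube complexes with finitely many hyperplanes (see \cite{DJ00,HW08,HW10}). The cube complexes are \emph{not} required to be compact.

\begin{lemma}\label{Lem: perfect}
The group $W(\Lambda)$ has no non-trivial perfect subgroup.
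\end{lemma}
\begin{proof}
In the Tits representation, which is faithful, $t_v$ sends the basis vector $e_u$ to $-e_u$, $e_u$ or $e_u+2e_v$. Hence $W(\Lambda)$ embeds in $\Gamma(2)$, where $\Gamma(N)$ is the group of invertible integer matrices congruent to the identity modulo $N$. The commutator subgroup of $\Gamma(2^i)$ lies in $\Gamma(2^{i+1})$ for $i\ge1$. So a perfect subgroup of $\Gamma(2)$ lies in $\bigcap_i\Gamma(2^i)=\{1\}$.
\end{proof}

For a group $W$ and a finite group $Q$, the wreath product $W\wr Q$ is the set $W^Q\times Q$ with the multiplication
\begin{align}\label{Eq: wreath}
\bigl((u_q)_{q\in Q},a\bigr)\bigl((v_q)_{q\in Q},b\bigr)=\bigl((u_qv_{qa})_{q\in Q},ab\bigr).
\end{align}
If $W$ is a right-angled Coxeter group, then so is $W^Q$. In that case every finitely generated subgroup of $W\wr Q$ is virtually special.

\subsection{Finiteness properties}\label{Subsec: FP2}

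Let $G$ be a group of type $\FP_2$. The only consequence of this hypothesis that we use is the following (see \cite{BS78}): there are a finitely presented group $\widehat G$ and a surjection
$$
\pi\colon\widehat G\twoheadrightarrow G \quad\text{whose kernel is perfect}.
$$
If $G$ is finitely presented, one may take $\widehat G=G$.

Fix a finite presentation of $\widehat G$ whose relators have length at most $\ell\ge1$, and let $\widehat S$ be the set of elements of length at most $\ell$. Then
\begin{align}\label{Eq: triangular}
\widehat G=\bigl\langle\,\widehat S\ \big|\ ab=c \text{ for all $a,b,c\in\widehat S$ with $ab=c$ in $\widehat G$}\,\bigr\rangle .
\end{align}
Indeed, these relations express each element of $\widehat S$ in the original generators, and they imply each original relator by multiplying it out letter by letter. We call $\pi(\widehat S)$ a \emph{triangular} generating set of $G$.

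\subsection{Schreier graphs and trees}

Let $S$ be a generating set of a group $G$, and let $X$ be a $G$-set. The \emph{Schreier graph} $\Sch(X)$ has vertex set $X$, and distinct points $x,y$ are adjacent if $y\in xS$. The ball of radius $r$ around $x$ is $xS^r$. A subset of $X$ is \emph{$r$-connected} if any two of its points are linked by a finite sequence of its points in which consecutive terms are at distance at most $r$.

\begin{definition}\label{Def: asdim}
We write $\asdim X\le d$ if, for every $r\ge1$, there are an integer $k$ and a colouring $X\to[0,d]$ such that each monochromatic $r$-connected subset of $X$ has at most $k$ elements.
\end{definition}

This is Gromov's asymptotic dimension, taken uniformly over the orbits. It does not depend on $S$.

A finite graph has \emph{treewidth} at most $t$ if there are sets $B_v$ of at most $t+1$ vertices, indexed by the vertices $v$ of a tree, with two properties: each edge has both ends in some $B_v$, and for each vertex $x$ the set $\{v\mid x\in B_v\}$ is a non-empty subtree. The treewidth of a finite $G$-set means that of its Schreier graph.

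\begin{definition}
Let $m\ge1$. An \emph{$m$-map} on a graph is a map $f$ from its vertices to the vertices of a forest $T$ such that
\bna
\item all degrees in $T$ are at most $m$,
\item adjacent vertices are sent to vertices at distance at most $m$,
\item every fibre of $f$ has at most $m$ elements.
\ee
\end{definition}

\begin{theorem}[{\cite{DO95}}]\label{Thm: DO}
For all $t$ and $\Delta$, there is $m$ such that every finite graph of treewidth at most $t$ and degrees at most $\Delta$ has an $m$-map.
\end{theorem}

More precisely, \cite{DO95} gives a map to a tree which sends adjacent vertices to equal or adjacent vertices, and whose fibres have size at most a constant $m_0(t,\Delta)$. After deleting the edges of the tree that are not images of edges, its degrees are at most $m_0\Delta$.

The next lemma is standard (compare \cite{BST12}).

\begin{lemma}\label{Lem: trees}
Let $X$ be a $G$-set and let $m\ge1$. If every finite subset of $\Sch(X)$ has an $m$-map, then $\asdim X\le1$.
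\end{lemma}
\begin{proof}
Fix $r\ge1$, and set $h:=mr$ and $k:=m(1+m+\cdots+m^{2h})$. Let $A\subset X$ be finite, and choose an $m$-map $f\colon AS^r\to T$. Points of $A$ at distance at most $r$ have images at distance at most $h$. Choose a root in each component of $T$. For $x\in A$, let $j(x)$ be the integer part of $1/h$ times the depth of $f(x)$, and colour $x$ by the parity of $j(x)$.

Let $x,y\in A$ have the same colour and be at distance at most $r$. Then $|j(x)-j(y)|\le1$, so $j(x)=j(y)=:j$. The path from $f(x)$ to $f(y)$ stays at depth at least $(j-1)h$. Hence $f(x)$ and $f(y)$ have the same ancestor at depth $\max\{0,(j-1)h\}$. It follows that $f$ sends each monochromatic $r$-connected subset of $A$ into a ball of radius $2h$. Such a subset has at most $k$ elements.

An $r$-connected set with more than $k$ elements contains an $r$-connected set with exactly $k+1$ elements. So the required property of a colouring can be tested on finite subsets, and the compactness of $\{0,1\}^X$ gives a colouring of all of $X$.
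\end{proof}

\section{Approximable actions and cells}\label{Sec: cells}

In this section, $G$ is a group with a generating set $S$. We show that an approximable action of dimension at most one can be covered by an action whose cells are controlled by a single finite quotient.

\begin{definition}\label{Def: approximable}
A $G$-set $X$ is \emph{approximable} if, for every $x\in X$ and every finite subset $E\subset G$, there are a finite $G$-set $Z$ and a point $z\in Z$ such that
$$
G_x\cap E=G_z\cap E .
$$
\end{definition}

In other words, each point stabilizer is a limit of subgroups of finite index in the Chabauty topology.

\begin{example}\label{Ex: approximable}\
\bnum
\item A $G$-set with finite orbits is approximable.
\item Suppose that $G$ is \emph{subgroup separable}, i.e., each finitely generated subgroup is an intersection of subgroups of finite index. Then every $G$-set is approximable. Indeed, some subgroup of finite index contains the subgroup generated by $G_x\cap E$ and avoids the finite set $E\setminus G_x$.
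\ee
\end{example}

\begin{lemma}\label{Lem: balls}
Let $x$ and $z$ be points of two $G$-sets with $G_x\cap S^{2r+1}=G_z\cap S^{2r+1}$. Then $xg\mapsto zg$ $(g\in S^r)$ defines a bijection $\iota\colon xS^r\to zS^r$. Moreover,
$$
ys=y'\iff\iota(y)s=\iota(y') \qquad\text{for $y,y'\in xS^r$ and $s\in S$}.
$$
\end{lemma}
\begin{proof}
For $g,h\in S^r$ and $s\in S$, we have $gsh^{-1}\in S^{2r+1}$. Hence $xgs=xh$ if and only if $zgs=zh$. The case $s=1$ shows that $\iota$ is well-defined and bijective.
\end{proof}

Let $Y$ be a $G$-set with a colouring $\chi\colon Y\to\{0,1\}$. A \emph{cell} is a connected component of $\chi^{-1}(0)$ or of $\chi^{-1}(1)$ in $\Sch(Y)$. We write $[y]$ for the cell containing $y$. Two distinct cells are \emph{adjacent} if an edge joins them; they then have different colours. The \emph{star} $\St(C)$ of a cell $C$ is the union of $C$ and all cells adjacent to it. It is connected and contains $CS$.

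\begin{definition}\label{Def: cell datum}
A \emph{cell datum} $(Y,\chi,Q,p)$ consists of a $G$-set $Y$, a colouring $\chi\colon Y\to\{0,1\}$, a finite quotient $Q$ of $G$ and a $G$-equivariant map $p\colon Y\to Q$ such that
\begin{align}\label{Eq: injective}
\text{$p$ is injective on $\St(C)$ for every cell $C$.}
\end{align}
Here $G$ acts on $Q$ by right multiplication.
\end{definition}

\begin{proposition}\label{Prop: cell datum}
Let $X$ be an approximable $G$-set with $\asdim X\le1$. Then there is a cell datum $(X\times Q,\chi,Q,p)$, where $G$ acts diagonally and $p$ is the second projection.
\end{proposition}
\begin{proof}
By Definition \ref{Def: asdim}, there are an integer $k$ and a colouring $X\to\{0,1\}$ whose cells have at most $k$ elements. Set $r:=2k$. As $x$ runs over $X$, only finitely many sets $G_x\cap S^{2r+1}$ occur. Taking a finite disjoint union, we find one finite $G$-set $Z$ such that each of these sets equals $G_z\cap S^{2r+1}$ for some $z\in Z$. Let $Q$ be the image of $G$ in the symmetric group of $Z$. We give $(x,q)\in X\times Q$ the colour of $x$.

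Let $C$ be a cell of $X\times Q$, and let $x$ be the first coordinate of one of its points. The projection to $X$ of any cell is connected and monochromatic, so it has at most $k$ elements. Therefore $\St(C)\subset xS^r\times Q$. Let $\iota\colon xS^r\to Z$ be the injection given by Lemma \ref{Lem: balls}, and define
$$
\kappa\colon\St(C)\to Z,\qquad\kappa(y,q):=\iota(y)q^{-1}.
$$
If $(y,q)$ and $(ys,qs)$ both lie in $\St(C)$ for some $s\in S$, then $\iota(ys)=\iota(y)s$, and hence $\kappa(ys,qs)=\kappa(y,q)$. Since $\St(C)$ is connected, $\kappa$ has a constant value $z_0$. Thus $\iota(y)=z_0q$ for all $(y,q)\in\St(C)$. As $\iota$ is injective, $q$ determines $y$.
\end{proof}

\section{Walls and right-angled Coxeter groups}\label{Sec: walls}

In this section, we attach a right-angled Coxeter group to a cell datum and prove the factorization theorem. Let $G$ be of type $\FP_2$, and let $S=\pi(\widehat S)$ be a triangular generating set. We fix a cell datum $(Y,\chi,Q,p)$ with respect to $S$, and write $\bar g$ for the image of $g\in G$ in $Q$.

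\subsection{Walls}

\begin{definition}\
\bnum
\item For adjacent cells $C$ and $D$ of colours $0$ and $1$ respectively, we set
$$
w(C,D)=w(D,C):=\bigl(p(C),p(D)\bigr).
$$
A \emph{wall} is an ordered pair of subsets of $Q$ of this form.
\item A pair $(q,q')$ of elements of $Q$ \emph{crosses} a wall $(A,B)$ if one of $q,q'$ lies in $A$ and the other lies in $B$.
\item A \emph{triangle} is a triple $(q,qa,qab)$ with $q\in Q$ and $a,b,ab\in S$. Its \emph{sides} are $(q,qa)$, $(qa,qab)$ and $(q,qab)$. It \emph{meets} a wall if one of its sides crosses the wall.
\ee
\end{definition}

The vertices of a triangle need not be distinct. There are only finitely many walls, and the two sets forming a wall are disjoint by \eqref{Eq: injective}.

\begin{lemma}\label{Lem: triangles}
Let $C$ and $D$ be adjacent cells.
\bnum
\item\label{it: two sides} If a triangle meets $w(C,D)$, then its vertices lie in $p(C)\cup p(D)$, and exactly two of its three sides cross $w(C,D)$.
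\item\label{it: same cell} Let $D'\ne D$ be another cell adjacent to $C$. Then $w(C,D')\ne w(C,D)$, and no triangle meets both of these walls.
\ee
\end{lemma}
\begin{proof}
(i) Number the vertices of the triangle $(q,qa,qab)$ as $q_1,q_2,q_3$, so that $q_1=p(y_1)$ with $y_1\in C$ and $q_2\in p(D)$. There is a point $y\in Y$ over $q$ such that the entry of $(y,ya,yab)$ in the position of $q_1$ is $y_1$. Let $y_2$ and $y_3$ be the entries in the positions of $q_2$ and $q_3$. Since $a,b,ab\in S$, any two of $y_1,y_2,y_3$ are equal or adjacent.

In particular $y_2\in\St(C)$. As $p(y_2)\in p(D)$ and $D\subset\St(C)$, we get $y_2\in D$ from \eqref{Eq: injective}. The point $y_3$ has the colour of $y_1$ or the colour of $y_2$, so it lies in $C$ or in $D$. Thus the three vertices are distributed between the disjoint sets $p(C)$ and $p(D)$, and each set receives at least one. Hence exactly two sides cross the wall.

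(ii) By \eqref{Eq: injective}, the non-empty sets $p(C)$, $p(D)$ and $p(D')$ are pairwise disjoint. So the walls are different. By (i), a triangle meeting $w(C,D)$ has no vertex in $p(D')$.
\end{proof}

Let $\Lambda$ be the finite graph whose vertices are the walls, where two distinct walls are joined if some triangle meets both. We set $W:=W(\Lambda)$.

\subsection{The homomorphism $\Psi$}

For $q\in Q$ and $s\in S$, we define
\begin{align}\label{Eq: psi}
\psi(q,s):=\prod_{w\text{ crossed by }(q,qs)}t_w\ \in W.
\end{align}
The triangle $(q,qs,qs)$ meets all walls in this product. Hence the factors commute, and their order is irrelevant.

\begin{proposition}\label{Prop: Psi}
There is a homomorphism $\Psi\colon G\to W\wr Q$ such that
$$
\Psi(s)=\bigl((\psi(q,s))_{q\in Q},\bar s\bigr)\qquad\text{for all $s\in S$}.
$$
\end{proposition}
\begin{proof}
Define $\Psi$ on $S$ by this formula. Let $a,b,ab\in S$ and $q\in Q$. The generators which occur in $\psi(q,a)$, $\psi(qa,b)$ or $\psi(q,ab)$ correspond to the walls met by the triangle $(q,qa,qab)$. They are commuting involutions. By Lemma \ref{Lem: triangles}~(i), each of them occurs in exactly two of the three products. Therefore
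$$
\psi(q,a)\,\psi(qa,b)=\psi(q,ab).
$$
In view of \eqref{Eq: wreath}, this says that $\Psi(a)\Psi(b)=\Psi(ab)$.

By the presentation \eqref{Eq: triangular}, the map $\Psi\circ\pi$ on $\widehat S$ extends to a homomorphism $\widehat\Psi\colon\widehat G\to W\wr Q$. Its composition with $W\wr Q\to Q$ factors through $G$. So $\widehat\Psi(\ker\pi)$ is a perfect subgroup of $W^Q$, and it is trivial by Lemma \ref{Lem: perfect}. Hence $\widehat\Psi$ factors through $G$.
\end{proof}

We extend the notation \eqref{Eq: psi} by writing $\Psi(g)=((\psi(q,g))_{q\in Q},\bar g)$ for all $g\in G$. Then
\begin{align}\label{Eq: cocycle}
\psi(q,gh)=\psi(q,g)\,\psi(qg,h)\qquad\text{for $q\in Q$ and $g,h\in G$}.
\end{align}

\subsection{The action on cells}

For a wall $w$ and a cell $C$, we set
\begin{align}\label{Eq: action}
C\cdot t_w:=
\begin{cases}
D&\text{if $D$ is adjacent to $C$ and $w(C,D)=w$},\\
C&\text{if there is no such cell $D$}.
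\end{cases}
\end{align}

\begin{lemma}\label{Lem: action}
Formula \eqref{Eq: action} defines an action of $W$ on the set of cells.
\end{lemma}
\begin{proof}
By Lemma \ref{Lem: triangles}~(ii), the cell $D$ is unique if it exists. Since $w(C,D)=w(D,C)$, the square of each $t_w$ acts trivially. Let $w$ and $w'$ be joined in $\Lambda$. Again by Lemma \ref{Lem: triangles}~(ii), no cell is moved by both $t_w$ and $t_{w'}$. These two permutations have disjoint supports, so they commute.
\end{proof}

\begin{lemma}\label{Lem: tracking}
For all $y\in Y$ and $g\in G$, we have
$$
[yg]=[y]\cdot\psi(p(y),g).
$$
\end{lemma}
\begin{proof}
By \eqref{Eq: cocycle} and induction on length, we may assume that $g=s\in S$. Set $C:=[y]$ and $D:=[ys]$.

Let $t_w$ be a factor of $\psi(p(y),s)$ which moves $C$, say $w=w(C,C')$. The pair $(p(y),p(ys))$ crosses $w$ and $p(y)\in p(C)$, so $p(ys)\in p(C')$. Both $ys$ and $C'$ are contained in $\St(C)$. Hence $ys\in C'$ by \eqref{Eq: injective}, that is, $C'=D$. By symmetry, a factor which moves $D$ must send it to $C$.

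If $C=D$, it follows that no factor moves $C$, as required. If $C\ne D$, then $C$ and $D$ are adjacent, and $t_{w(C,D)}$ is a factor of $\psi(p(y),s)$. This factor exchanges $C$ and $D$, and every other factor fixes both. So the product sends $C$ to $D$.
\end{proof}

We can now prove the factorization theorem.

\begin{theorem}\label{Thm: factorization}
Let $G$ be a group of type $\FP_2$, and let $X$ be an approximable $G$-set with $\asdim X\le1$. Then there are a finite group $Q$, a right-angled Coxeter group $W$ and a homomorphism $\Psi\colon G\to W\wr Q$ whose kernel acts trivially on $X$. In particular, the action on $X$ factors through a virtually special quotient of $G$.
\end{theorem}
\begin{proof}
The hypotheses on $X$ do not depend on the generating set, so we may use a triangular one. Proposition \ref{Prop: cell datum} gives a cell datum with $Y=X\times Q$. Let $\Psi$ be the homomorphism of Proposition \ref{Prop: Psi}.

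Let $g\in\ker\Psi$ and $y\in Y$. Then $p(yg)=p(y)$ because $\bar g=1$, and $[yg]=[y]$ by Lemma \ref{Lem: tracking}. Since $p$ is injective on $[y]$, we get $yg=y$. So $g$ acts trivially on $X\times Q$, and hence on $X$.
\end{proof}

\section{Virtual specialness: finite actions}\label{Sec: finite}

In this section, we prove the characterization of virtually special groups and discuss its hypotheses. The first proposition is essentially contained in \cite{Sal21}. We include a proof because we need it in this particular form.

\begin{proposition}\label{Prop: intervals}
Let $G$ be a virtually special group with a generating set $S$. There are an integer $L$ and a separating sequence of actions of $G$ on intervals $Z_n=[0,m_n]$ such that
$$
|zs-z|\le L\qquad\text{for all $n$, $z\in Z_n$ and $s\in S$}.
$$
\end{proposition}
\begin{proof}
We begin with $G=W(\Lambda)$ and its standard generators. Let $g=t_{v_1}\cdots t_{v_l}\ne1$ be a shortest expression. Set $i_1:=1$. As long as possible, let $i_{j+1}$ be the least index $i>i_j$ such that $v_i$ is neither equal nor joined to $v_{i_j}$. This gives $i_1<\cdots<i_m$. Put $u_j:=v_{i_j}$ and $i_{m+1}:=l+1$. For $i_j<i<i_{j+1}$, the vertex $v_i$ is joined to $u_j$. Otherwise the first such $i$ with $v_i=u_j$ would let us shorten the expression.

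Let $t_v$ act on $[0,m]$ by exchanging $j-1$ and $j$ for each $j$ with $u_j=v$. Consecutive vertices $u_j,u_{j+1}$ are neither equal nor joined. So these transpositions are disjoint, and generators at joined vertices have disjoint supports. We obtain an action of $W(\Lambda)$ in which the generators move points by at most $1$. The letter at position $i_j$ sends $j-1$ to $j$. For $i_j<i<i_{j+1}$, the vertex $v_i$ differs from $u_j$, and also from $u_{j+1}$ if $j<m$, so $t_{v_i}$ fixes $j$. Hence $g$ sends $0$ to $m\ne0$.

In general, let $H$ be a subgroup of finite index $d$ in $G$ which embeds in $W(\Lambda)$. Choose representatives $1=g_0,g_1,\ldots,g_{d-1}$ of $H\backslash G$. Let $Z$ be a one-point set or one of the above $W(\Lambda)$-sets. Then $G$ acts on $Z\times[0,d-1]$ by
$$
(z,i)g:=(z\cdot g_igg_{i'}^{-1},\,i'),\qquad\text{where }Hg_ig=Hg_{i'}.
$$
We identify this set with an interval by $(z,i)\mapsto dz+i$. Only finitely many elements $g_isg_{i'}^{-1}$ with $s\in S$ occur, so the displacements are bounded independently of $Z$. An element outside $H$ moves every point $(z,0)$, and a non-trivial element of $H$ moves $(0,0)$ for a suitable $Z$.
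\end{proof}

The next theorem is our main result.

\begin{theorem}\label{Thm: main}
Let $G$ be a group of type $\FP_2$ with any generating set $S$. The following conditions are equivalent.
\bna
\item $G$ is virtually special.
\item $G$ has a separating sequence of finite $G$-sets of bounded treewidth.
\item There are an integer $t$, integers $r_n\to\infty$ and finite $G$-sets $X_n$ such that every ball of radius $r_n$ in $\Sch(X_n)$ has treewidth at most $t$, and every $g\ne1$ acts non-trivially on $X_n$ for infinitely many $n$.
\item $G$ has a faithful approximable $G$-set $X$ with $\asdim X\le1$.
\ee
\end{theorem}
\begin{proof}
(a) $\Rightarrow$ (b). The $G$-sets of Proposition \ref{Prop: intervals} have treewidth at most $L$, as one sees from the sets $B_j:=Z_n\cap[j,j+L]$ indexed by a path.

(b) $\Rightarrow$ (c). Take for $X_n$ the disjoint union of the first $n$ members of the sequence.

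(c) $\Rightarrow$ (d). Let $g\ne1$. Along a subsequence, choose $x_n\in X_n$ with $x_ng\ne x_n$. Passing to a further subsequence, we may assume that the stabilizers $G_{x_n}$ converge in $\{0,1\}^G$. The limit is a subgroup $H_g$ which does not contain $g$. Hence
$$
X:=\bigsqcup_{g\ne1}H_g\backslash G
$$
is a faithful $G$-set. The stabilizer of a coset $H_gh$ is the limit of the stabilizers of the points $x_nh$, so $X$ is approximable.

By Lemma \ref{Lem: balls}, the ball of radius $r$ around the coset $H_g$ is isomorphic to $x_nS^r$ for large $n$ in the subsequence. Its treewidth is therefore at most $t$. Treewidth does not increase under taking subgraphs or disjoint unions, so every finite subset of $\Sch(X)$ has treewidth at most $t$. The degrees are at most $|S|$. Theorem \ref{Thm: DO} and Lemma \ref{Lem: trees} now give $\asdim X\le1$.

(d) $\Rightarrow$ (a). The homomorphism $\Psi$ of Theorem \ref{Thm: factorization} is injective.
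\end{proof}

\begin{remark}
The bound on balls in (c) holds whenever the Schreier graphs resemble graphs of large girth. Suppose that there are graphs $\Gamma_n$ of degrees at most $m$ whose girths tend to infinity, and maps $f_n\colon X_n\to\Gamma_n$ which have fibres of size at most $m$ and send adjacent points to vertices at distance at most $m$. Once the girth exceeds $2m(r+1)+1$, the restriction of $f_n$ to a ball of radius $r$ is an $m$-map to a ball of radius $m(r+1)$ in $\Gamma_n$. The preimages of the balls of radius $m$ in this tree then bound the treewidth in terms of $m$.
\end{remark}

\begin{corollary}\label{Cor: kernel}
Let $G$ be of type $\FP_2$ and let $t\ge1$. There is a normal subgroup $N_t$ of $G$ such that $G/N_t$ is virtually special and $N_t$ acts trivially on every finite $G$-set of treewidth at most $t$. If $G$ has no non-abelian free subgroup, then $G/N_t$ is virtually abelian.
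\end{corollary}
\begin{proof}
Let $X$ be the disjoint union of representatives of all such $G$-sets. It is approximable, and $\asdim X\le1$ by Theorem \ref{Thm: DO} and Lemma \ref{Lem: trees}. So Theorem \ref{Thm: factorization} applies. For the last assertion, recall that two elements of a right-angled Artin group either commute or generate a free group of rank two (\cite{Bau81}), and that a free subgroup of $G/N_t$ lifts to $G$.
\end{proof}

\begin{corollary}
Let $G$ be a subgroup separable group of type $\FP_2$. Then $G$ is virtually special if and only if it acts faithfully on the vertices of a tree of bounded degree by permutations, each of which moves the vertices a bounded distance.
\end{corollary}
\begin{proof}
Such an action has asymptotic dimension at most one by Lemma \ref{Lem: trees}, and it is approximable by Example \ref{Ex: approximable}. Thus Theorem \ref{Thm: main} applies. For the converse, place the intervals of Proposition \ref{Prop: intervals} one after another along a ray.
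\end{proof}

\begin{example}\
\bnum
\item A closed orientable aspherical $3$-manifold has virtually special fundamental group if and only if it carries a Riemannian metric of non-positive curvature (\cite{Ago13,Liu13,PW18}). By Theorem \ref{Thm: main}, such a metric exists if and only if the fundamental group has a separating sequence of finite actions of bounded treewidth.
\item The braid group on four strands is not virtually special (\cite{WY26}). Hence, for a braid group on at least four strands, the subgroup $N_t$ of Corollary \ref{Cor: kernel} is non-trivial for every $t$.
\ee
\end{example}

\begin{example}\label{Ex: sharp}
We show that each hypothesis of Theorem \ref{Thm: factorization} is needed. Recall that virtually special groups are linear over $\Z$, so they are residually finite and virtually torsion-free.
\bnum
\item \emph{Type $\FP_2$.} The lamplighter group $(\Z/2)\wr\Z$ acts on $\Z/2\times\Z/n$. One generator shifts the second coordinate, and the other exchanges $(0,0)$ and $(1,0)$. These actions are separating. Deleting those two points leaves a union of paths, so the treewidth is at most $3$. The group is finitely generated but not virtually torsion-free.

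\item \emph{Approximability.} Houghton's group $H_3$ consists of the permutations of three rays which are translations far out on each ray. It is finitely presented (\cite{Bro87}), and its defining action has asymptotic dimension at most one by Lemma \ref{Lem: trees}. It contains the infinite simple group of even finitary permutations, so it is not residually finite.

\item \emph{Dimension one.} Let $A:=\mathbb F_2[u^{\pm1},v^{\pm1}]/(1+u+v)$ and $G:=A\rtimes\Z^2$, where $\Z^2$ acts through $u$ and $v$. This group is obtained from Baumslag's group \cite{Bau72} by adding one relation, so it is finitely presented. It is not virtually torsion-free.

Let $\varphi\colon A\to\mathbb F_2$ be a non-zero linear form invariant under $n\Z^2$, and set $H:=\ker\varphi\rtimes n\Z^2$. The finite $G$-sets $H\backslash G$ are separating, since $A$ is a residually finite ring. Each of them has a two-to-one equivariant map onto the discrete torus $(\Z/n)^2$. These tori have asymptotic dimension two uniformly in $n$. Pulling back colourings, we see that the disjoint union of the sets $H\backslash G$ is a faithful approximable $G$-set of asymptotic dimension at most two.
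\ee
\end{example}

\section{Virtual specialness: measure-preserving actions}\label{Sec: measure}

In this section, $F$ is the free group on a finite non-empty set $B$, and $|u|$ is the length of $u\in F$. Let $F$ act on a standard probability space $(\Omega,\mu)$. We assume that the action preserves $\mu$ and is free on a set of full measure.

\begin{definition}
The \emph{bounded full group} $\Full$ consists of the measurable bijections $g$ of $\Omega$ of the form
$$
\omega g=\omega\cdot c(\omega,g),
$$
where $c(\,\cdot\,,g)\colon\Omega\to F$ is measurable and takes finitely many values. Bijections which agree almost everywhere are identified.
\end{definition}

This is the $L^\infty$ counterpart of the $L^1$ full group of Le Ma\^itre (\cite{LeM18}).

Let $\lambda$ be a map from an $F$-set to a finite set. The \emph{$R$-pattern} of a point $\omega$ is the function $u\mapsto\lambda(\omega u)$ on $\{u\in F\mid|u|\le R\}$. The following approximation lemma and its proof are known (see \cite{Bow03,KN12}).

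\begin{lemma}\label{Lem: periodic}
Let $\lambda$ be a measurable map from $\Omega$ to a finite set $\Sigma$, and let $R\ge1$. There is a finite $F$-set $Z$ with a map $\lambda\colon Z\to\Sigma$ such that
\bnum
\item the $R$-patterns of the points of $Z$ are exactly those that occur in $\Omega$ with positive measure,
\item no $u\in F$ with $0<|u|\le R$ fixes a point of $Z$.
\ee
\end{lemma}
\begin{proof}
For an $R$-pattern $\alpha$, let $n(\alpha)$ be the measure of the set of points with pattern $\alpha$. For $b\in B$, let $n_b(\alpha,\beta)$ be the measure of the set of $\omega$ such that $\omega$ has pattern $\alpha$ and $\omega b$ has pattern $\beta$. The invariance of $\mu$ gives
\begin{align}\label{Eq: matching}
\sum_\beta n_b(\alpha,\beta)=n(\alpha)=\sum_\beta n_b(\beta,\alpha)\qquad\text{for all $\alpha$ and $b$}.
\end{align}
This is a finite homogeneous linear system over $\Z$. Since it has a non-negative real solution, it has a non-negative integral solution $N(\alpha),N_b(\alpha,\beta)$ with the same support.

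Let $Z$ consist of $N(\alpha)$ points of type $\alpha$ for each $\alpha$, and write $\alpha_z$ for the type of $z$. By \eqref{Eq: matching}, we can let each $b\in B$ act as a permutation which sends exactly $N_b(\alpha,\beta)$ points of type $\alpha$ to points of type $\beta$. Set $\lambda(z):=\alpha_z(1)$.

We claim that $\alpha_z(u)=\lambda(zu)$ for $|u|\le R$. Let $u=eu'$ with $e\in B\cup B^{-1}$ and $|u'|=|u|-1$. The types of $z$ and $ze$ are the patterns of $\omega$ and $\omega e$ for some $\omega\in\Omega$. Hence $\alpha_z(u)=\alpha_{ze}(u')$, and the claim follows by induction on $|u|$. This proves (i).

To obtain (ii), take the product of $Z$ with a finite quotient of $F$ in which all $u$ with $0<|u|\le R$ are non-trivial, and let $\lambda$ depend on the first coordinate only.
\end{proof}

\begin{theorem}\label{Thm: full group}
A finitely presented group embeds in $\Full$ if and only if it is virtually special.
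\end{theorem}
\begin{proof}
Let $G\subset\Full$ be finitely presented, with a generating set $S$. We remove an $F$-invariant null set so that $F$ acts freely and $G$ acts on all of $\Omega$. Then
\begin{align}\label{Eq: c}
c(\omega,gh)=c(\omega,g)\,c(\omega g,h)\qquad\text{for $\omega\in\Omega$ and $g,h\in G$}.
\end{align}
The map $\lambda(\omega):=(c(\omega,s))_{s\in S}$ takes finitely many values. Choose $\ell\ge1$ with $|c(\omega,s)|\le\ell$ for all $\omega$ and $s$. After removing another invariant null set, every pattern of $\lambda$ which occurs, of any radius, occurs with positive measure. The $G$-set $\Omega$ is still faithful.

The Schreier graph of the $F$-set $\Omega$ is a forest of degree $2|B|$, and the elements of $S$ move points by at most $\ell$ in this forest. By Lemma \ref{Lem: trees}, the $G$-set $\Omega$ has asymptotic dimension at most one.

We next show that it is approximable. Present $G$ as a monoid generated by $S$, with finitely many relations of the form $s_1\cdots s_j=1$. Let $n$ be any integer at least as large as the lengths of these relations. Apply Lemma \ref{Lem: periodic} with $R:=n\ell$. For $z\in Z$, write $\lambda(z)=(c(z,s))_{s\in S}$ and put $zs:=z\cdot c(z,s)$. Extend $c(z,\,\cdot\,)$ to words in $S$ by the rule \eqref{Eq: c}.

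For a word $\mathbf s$ of length at most $n$, the element $c(z,\mathbf s)$ has length at most $R$. It is determined by the $R$-pattern of $z$, by the same rule in $Z$ as in $\Omega$. Every pattern in $Z$ occurs in $\Omega$, so $c(z,\mathbf s)=1$ whenever $\mathbf s$ is a relator. Hence $Z$ is a finite $G$-set. Given $\omega\in\Omega$, choose $z\in Z$ with the same $R$-pattern. For $g\in S^n$, freeness and Lemma \ref{Lem: periodic}~(ii) give
$$
\omega g=\omega\iff c(\omega,g)=1\iff zg=z .
$$
Since $n$ can be arbitrarily large, $\Omega$ is approximable. So $G$ is virtually special by Theorem \ref{Thm: main}.

Conversely, let $G$ be virtually special, and take the $G$-sets $Z_n=[0,m_n]$ of Proposition \ref{Prop: intervals}. Fix $b\in B$. By the Rokhlin lemma, there are sets $A_n$ of positive measure such that the sets $A_nb^j$ $(j\in Z_n)$ are pairwise disjoint for each $n$. Let $T_n$ be their union. Since $\mu$ has no atoms, we can shrink the sets $A_n$ one after another so that
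$$
(m_n+1)\sum_{i>n}\mu(T_i)<\mu(A_n)\qquad\text{for all $n$}.
$$
Then the set $A_n'$ of $\omega\in A_n$ such that no $\omega b^j$ $(j\in Z_n)$ lies in $\bigcup_{i>n}T_i$ has positive measure. The sets $A'_nb^j$, for all $n$ and all $j\in Z_n$, are pairwise disjoint. We let $g\in G$ act by
$$
\omega b^j\longmapsto\omega b^{\,jg}\qquad\text{for $\omega\in A_n'$ and $j\in Z_n$},
$$
and trivially elsewhere. For each $g$, the integers $jg-j$ are bounded. So this defines a homomorphism $G\to\Full$, and it is injective because the $G$-sets $Z_n$ are separating.
\end{proof}

Recall that the \emph{topological full group} of an action of $F$ on a Cantor set consists of the homeomorphisms which agree locally with elements of $F$.

\begin{corollary}\label{Cor: topological}
Let $F$ act on a Cantor set by homeomorphisms. Suppose that there is an invariant probability measure of full support for which the action is free almost everywhere. Then every finitely presented subgroup of the topological full group is virtually special. This applies in particular to the full shift $\Sigma^F$ over a finite alphabet $\Sigma$ with at least two letters.
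\end{corollary}
\begin{proof}
By compactness, each element of the topological full group uses only finitely many elements of $F$. A non-trivial element moves every point of some non-empty open set, and such a set has positive measure. Hence the topological full group embeds in the bounded full group, and Theorem \ref{Thm: full group} applies. For the full shift, use the uniform Bernoulli measure.
\end{proof}

\begin{remark}
Boundedness is essential in Theorem \ref{Thm: full group}. If the functions $c(\,\cdot\,,g)$ may take infinitely many values, then the tower construction in its proof works for any separating sequence of finite $G$-sets. It then embeds every countable residually finite group.
\end{remark}

\end{document}
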